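# Any bias selects the phase: Ising Glauber dynamics on regular trees at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the ferromagnetic Ising model on the $d$-regular tree, started from i.i.d. spins with any plus density $p>1/2$, converges to the plus phase. This holds for every $d\ge3$ and every positive temperature, and confirms on the regular tree a prediction of Caputo and Martinelli. The main step shows that, apart from the plus and minus phases, every Gibbs measure that is a limit of factors of i.i.d. is linearly unstable. For $p=1/2$ we find a dynamical transition at the Kesten–Stigum threshold.

## 1. Introduction

Lacker, Ramanan and Wu [LRW] showed that the neighborhood of a typical particle in a large sparse network of diffusions obeys an autonomous, non-Markovian local equation. Spin-flip systems obey an analogous equation [R]. These equations describe the evolution at finite times. They leave open which equilibrium is selected when there are several. Lacker and Zhang [LZ] raised the long-time problem. Hu and Ramanan [HR] proved convergence for a Markovian variant of the equation and asked for its basins of attraction. We settle phase selection from i.i.d. initial data for the true dynamics of the Ising model.

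Let $\mathbb T$ be the $d$-regular tree with root $o$, where $d\ge3$. Let $0<\beta<\infty$ and $\theta=\tanh\beta$. Let $E_\Lambda$ resample the spins in a finite set $\Lambda$ according to the zero-field Ising model. Glauber dynamics has generator $L=\sum_u(E_u-1)$ and semigroup $P_t$. Write $\mu_t=\mu_t^p$ for its law when the initial spins are independently $+1$ with probability $p$. Let $\mu^+,\mu^-,\mu^0$ be the plus, minus and free Gibbs measures. Then $\mu^+\neq\mu^-$ exactly when $(d-1)\theta>1$.

### Previous results

Caputo and Martinelli [CM] proved convergence to the plus phase on trees in two cases: $p$ close to $1$, or $p>1/2$ with degree and $\beta$ large in terms of $p$. They wrote: "We believe that in the case $h=0$, convergence to the plus phase should occur as soon as $p>\frac12$."

On random regular graphs, Gheissari, Sly and Sohn [GSS] proved rapid phase ordering for $d\ge7$ and $\beta\gtrsim(\log d)/d$. Li and Sly [LS] and Paliy and Sohn [PS] reached $\beta\gtrsim1/d$. These results allow worst-case starts, but need a bias above a positive threshold for each fixed $(d,\beta)$. Galanis and Štefankovič [GŠ] cover all degrees and all low temperatures from the all-plus start. On $\mathbb Z^2$, Gheissari and Sly [GS] treat $p$ close to $1$.

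The difficulty at small bias is that the tree has many glassy Gibbs measures that could trap the dynamics. At zero temperature trapping does occur for $d=3$ [Ho].

### New results

**Theorem 1.** For all $d\ge3$, $\beta\in(0,\infty)$ and $p>1/2$, we have $\mu_t^p\to\mu^+$ weakly. Moreover, for each local function $F$, $P_tF(\sigma)\to\mu^+(F)$ in probability when $\sigma\sim\mu_0^p$.

**Theorem 2.** Let $p=1/2$. If $(d-1)\theta^2<1$, then $\mu_t\to\mu^0$. If $(d-1)\theta^2>1$, then every limit point of $\mu_t$ is a Gibbs measure different from $\mu^-,\mu^0,\mu^+$.

The second half of Theorem 2 follows from known facts [Sh, BSV]. The same threshold decides whether $\mu^0$ is a factor of i.i.d. [O].

**Corollary 3.** Run the dynamics on a uniformly random $d$-regular graph on $n$ vertices, from i.i.d. spins with any fixed $p>1/2$.

1. For all $d\ge3$, $\beta$ and $\varepsilon>0$, there is a time $t$ independent of $n$ at which the magnetization per vertex is within $\varepsilon$ of $\mu^+(\sigma_o)$ with high probability.
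2. If $d\ge7$ and $\beta\ge\beta_0(d)$, then with high probability over the graph, the law at time $C\log n$ is within $o(1)$ in total variation of the Ising measure conditioned on nonnegative magnetization.

Our results concern the spin-flip model, not the diffusions of [LRW]. Also, [CM] work on the rooted tree and obtain, in their range of parameters, almost sure convergence with a rate. Theorem 1 concerns the homogeneous tree, and gives neither a rate nor almost sure convergence.

### Method

Let $\mathcal G$ be the set of Gibbs measures that are weak limits of factors of i.i.d. All limit points of $\mu_t$ lie in $\mathcal G$. Sections 3 and 4 show that every member of $\mathcal G\setminus\{\mu^\pm\}$ is linearly unstable. Section 5 deduces that $\partial_p\mu_t^p(\sigma_o)\to\infty$ unless $\mu^+$ or $\mu^-$ is a limit point. This divergence can occur only for a null set of $p$.

The interpolation in Section 3 is inspired by overlap-gap arguments [GaS, HS]. Lemma 5 gives conditional versions of Haagerup's inequality [Ha] and the star–edge entropy inequality [BS]. Sections 4 and 5 use a discrete Helffer–Sjöstrand representation, a form of censoring [PW], and a Lyapunov function of Donsker–Varadhan type.

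## 2. Preliminaries

If $(d-1)\theta\le1$, the Gibbs measure is unique and both theorems follow from monotonicity. We therefore assume $(d-1)\theta>1$. Constants $c,C>0$ and those in $\lesssim$ depend only on $d,\beta$ and on parameters already fixed.

View $\mathbb T$ as the Cayley graph of $\Gamma=\mathbb Z_2*\dots*\mathbb Z_2$. Invariance, equivariance and mass transport refer to $\Gamma$.

**Lemma 4.** The function $\varepsilon(t)=\|\mu_t-\mu_tE_o\|_{TV}$ is square integrable, and $\|\mu_t-\mu_tE_{\{o,u\}}\|_{TV}\lesssim\varepsilon(t)$ for $u\sim o$. All limit points of $\mu_t$ lie in $\mathcal G$, and $\frac d{dt}\mu_t(F)\to0$ for local $F$.

*Proof.* This is Holley's argument, as extended to trees in [Sh]. On a $d$-regular graph with $n$ vertices, let $\nu_t$ be the law of the dynamics and $\nu$ the Gibbs measure. Then $\mathrm{KL}(\nu_0\|\nu)\le Cn$ and
$$-\tfrac d{dt}\mathrm{KL}(\nu_t\|\nu)\ge\sum_u\mathrm{KL}(\nu_t\|\nu_tE_u).$$
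Apply Pinsker's inequality and restrict to the $R$-ball around each $u$. Letting the girth and then $R$ tend to infinity gives $\int\varepsilon^2<\infty$.

The kernel $E_oE_u$ is a uniform contraction on signed measures whose marginal off $\{o,u\}$ vanishes. It changes $\mu_t-\mu_tE_{\{o,u\}}$ by at most $2\varepsilon(t)$, which gives the second bound. Finally, $\mu_t(F-E_uF)$ is Lipschitz and square integrable in $t$, so it tends to zero. ∎

### Fields

Give each vertex three independent uniform labels $(\omega_v,\xi_v,\xi'_v)$. To treat limits of factors as random variables, pass to the ultrapower of this probability space. Its bounded random variables are represented by uniformly bounded sequences of functions of finitely many labels. Expectations are ultralimits, and conditional expectations given a subfamily of $\omega,\xi,\xi'$ act termwise.

Let $\mathcal F$ be the $\sigma$-field of sequences depending only on $\omega$, and write $\bar z=\mathbb E[z\mid\mathcal F]$. A *field* is an equivariant family of bounded random variables on this space, indexed by vertices or directed edges. Every $\mu\in\mathcal G$ is the law of a field.

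The *inputs* of $e=(u\to v)$ are the edges $(w\to u)$ with $w\ne v$. Iterated inputs are *upstream* of $e$. Let $(Bz)_e$ be the sum of $z$ over the inputs of $e$, and let $z^*_e$ be the value of $z$ on the reversed edge. Unless stated otherwise, $i,j,l$ denote edges into $o$. Put $\langle z\rangle=\mathbb E\sum_iz_i$, $\langle z;G\rangle=\langle z1_G\rangle$ and $\|z\|^2=\langle z^2\rangle$. Then
$$\langle z^*\rangle=\langle z\rangle,\qquad \langle y^*Bz\rangle=\langle z^*By\rangle. \tag{1}$$

### Messages

Let $\sigma\sim\mu\in\mathcal G$ and $f(x)=\operatorname{artanh}(\theta\tanh x)$. Given the spins outside the $R$-neighborhood of $e=(u\to v)$, the law of $(\sigma_u,\sigma_v)$ is proportional to $\exp(\beta\sigma_u\sigma_v+x_R\sigma_u+x'_R\sigma_v)$. By backward martingale convergence, $a_e=\lim f(x_R)$ exists. It is a field, and
$$a=f(Ba). \tag{2}$$
Given $a$, the spins form a Gibbs Markov chain $\mu_a$ with the limiting edge marginals. Let $\rho_e\in[c,\theta]$ be the correlation across $e$ under $\mu_a$, and let $\chi_v\in[c,1]$ be the standard deviation of $\sigma_v$. Differentiating the mean of $\sigma_v$ with respect to the cavity field at $u$ gives
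$$f'((Ba)_e)=\rho_e\chi_u/\chi_v. \tag{3}$$

A deterministic solution of (2) satisfies $a_i=f(\sum_ja_j-a_i)$, so all its values are equal. Hence it is $0$ or $\pm a^+$, and $\mu$ is $\mu^0$ or $\mu^\pm$. Every solution satisfies $a\le a^+$. By strict concavity of $f$ on $(0,\infty)$, we have $(d-1)f'((d-1)a^+)<1$.

### Consequences of independent labels

**Lemma 5.** The following statements hold. They also hold with the trivial $\sigma$-field in place of $\mathcal F$.

(a) Let $K(e,e')\ge0$ be a bounded, equivariant, $\mathcal F$-measurable kernel supported on pairs joined by a nonbacktracking path $e'=e_0,\dots,e_k=e$. Suppose each block of $K$ obtained by fixing one index $j$ and the edge $e_j$ has $\ell^2$ norm at most $\kappa$. If $\bar F=0$, then $\|KF\|\le d(k+2)\kappa\|F\|$.

(b) Every vertex field satisfies $\operatorname{Var}F_o\lesssim\sum_{u\sim o}\mathbb E(F_u-F_o)^2$.

(c) Let $q_v$ be a field of probability laws on subsets of the edges at $v$. Suppose both endpoints give each edge $e$ the same probability $\pi_e$. With $H$ denoting entropy,
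$$\mathbb E[H(\bar q_o)-H(q_o)]\ge\tfrac12\,\mathbb E\sum_i[H(\bar\pi_i)-H(\pi_i)].$$

*Proof.* First let $Z$ be a finite-range factor of the labels. Let $\Phi_v(Z)$ be an equivariant local functional, possibly with $\mathcal F$-measurable coefficients. Suppose the formal sum $\sum_v\Phi_v$ is convex under finitely supported changes of $Z$. Then
$$\mathbb E\Phi_o(Z)\ge\mathbb E\Phi_o(\bar Z). \tag{4}$$
Indeed, let $Z^S$ be the conditional expectation given $\mathcal F$ and the labels in $S$, where $S$ is an independent Bernoulli($s$) vertex set. Russo's formula and mass transport give
$$\tfrac d{ds}\mathbb E\Phi_o(Z^S)=\mathbb E\sum_v[\Phi_v(Z^{S\cup\{o\}})-\Phi_v(Z^{S\setminus\{o\}})].$$
This is nonnegative by Jensen's inequality.

(a) Fix an end of $\mathbb T$. A nonbacktracking path first moves toward it and then away from it. Split $K$ into $k+2$ pieces according to the number of edges pointing toward the end. Each piece is a direct sum over turning points, and each summand is dominated by a sum of at most $d$ of the given blocks. So $K$ has $\ell^2$ norm at most $\kappa'=d(k+2)\kappa$.

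Now apply (4) to $Z=(F,G)$ and $\Phi=\frac{\kappa'}2(F^2+G^2)-G\cdot KF$, with $G=KF/\kappa'$. For general fields, do this for representing sequences, after setting to zero all blocks of norm above $\kappa+\varepsilon$. This changes each entry with vanishing probability.

(b) Apply the same argument to the adjacency operator, whose norm is $2\sqrt{d-1}<d$.

(c) Take $\Phi_v=\frac12\sum_{e\ni v}H(\pi_e)-H(q_v)$. Rooting the tree writes $-\sum_v\Phi_v$ as a sum of conditional entropies, which is concave. Representing sequences can be given exactly matching marginals by flipping each bit with vanishing probability. ∎

**Lemma 6.** Let $m^n\ge0$ be uniformly bounded edge fields. Let $D_n$ be events with $0<\mathbb P(D_n)\to0$ and $\langle m^n\rangle\le C\,\mathbb P(D_n)$. Take any weak limit of the laws of $m^n$ given $D_n$. Almost surely, at each distance from $o$, at most two edges pointing toward $o$ have infinite total mass upstream.

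*Proof.* Consider a field of edge sets that touches $o$ with probability $\alpha\to0$. Lemma 5(c), with trivial $\sigma$-field, gives
$$\tfrac12\,\mathbb E[\deg o]\log(1/\alpha)\le\alpha\log(1/\alpha)+C\alpha.$$
Hence $\mathbb P(\deg o\ge3)\le\mathbb P(\deg o=1)+o(\alpha)$. Now remove all leaves repeatedly. A vertex is a leaf in at most one round, so in one of the first $N$ rounds the leaves have density at most $\alpha/N$. Apply the inequality in that round and let $N\to\infty$. It follows that vertices with three infinite branches in the edge set have density $o(\alpha)$.

Fix $k\ge1$ and $R$. Call $v$ a *fork* if three of its branches each carry mass more than $k$ within distance $R$. The set of edges within distance $R+1$ of a fork has density $O(\mathbb P(D_n))$. From this set delete the edges at vertices with three infinite branches, and also an independent $\varepsilon$-fraction of its edges. All remaining components are finite.

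A finite tree of total mass $S$ has at most $S/k$ vertices with three branches of mass more than $k$. Mass transport, followed by $\varepsilon\to0$, therefore gives
$$\mathbb P(v\text{ is a fork})\le(C/k+o(1))\,\mathbb P(D_n),$$
with $C$ independent of $R$. Let $n$, $R$ and $k$ tend to infinity, in that order. In the limit no vertex has three branches of infinite mass. ∎

**Lemma 7.** The measure $\mu^+$ is an isolated point of $\mathcal G$.

*Proof.* Suppose $\mu_n\to\mu^+$ in $\mathcal G\setminus\{\mu^+\}$, and put $\Delta=a^+-a\ge0$. Since $\mu_n(\sigma_o)=\mathbb E\tanh\sum_ia_i$, we have $0<\langle\Delta\rangle\to0$.

Also $cB\Delta\le\Delta\le\theta B\Delta$. So for a small fixed $\tau$, we have $\Delta\le\kappa B\Delta$ on $\{\Delta\le\tau\}$, with $\kappa(d-1)<1$. Thus $\langle\Delta\rangle\lesssim\mathbb P(D)$, where $D=\{\max_i\Delta_i>\tau\}$.

Apply Lemma 6 with $m=\Delta$. In the limit, $\Delta\le\theta^kB^k\Delta$ forces $\Delta=0$ on each edge with finite upstream mass. The same inequality then gives $\Delta_i\le C\theta^k$ for all $k$. This contradicts $\max_i\Delta_i\ge\tau$. ∎

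## 3. Random solutions of (2) are supercritical

**Theorem 8.** Let $a$ be a non-deterministic field satisfying (2). There is a field with the same law for which independent bond percolation with parameters $r_e=\exp(\overline{\log\rho_e})$ has an infinite cluster with positive probability.

We make $a$ nearly $\mathcal F$-measurable and assume that all clusters are finite. Steps 1–4 bound a cubic mass $M$ by the remaining fluctuations of $a$. Steps 5 and 6 show that those fluctuations are $o(M)$.

### Setup

Represent $a$ by factors of a single label per vertex. Use one coordinate of $\omega_v$ as the label when another coordinate of $\omega_v$ is at most $s$, and use $\xi_v$ otherwise. As $s$ runs from $0$ to $1$, the expected conditional variance given $\omega$ moves continuously from the full variance to zero. We may choose $s$ separately for each term of the sequence. So for every small $\eta>0$ there is a copy of $a$, depending on $(\omega,\xi)$, with
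$$\langle(a-\bar a)^2\rangle=\eta.$$
Assume that all $r$-clusters are almost surely finite for a sequence $\eta\to0$. No constant below depends on $\eta$.

A prime denotes the conditionally independent copy built from $(\omega,\xi')$. For $e=(u\to v)$, define
$$s_v=\exp(\overline{\log\chi_v}),\qquad w_e=r_es_u/s_v,\qquad b=\mathbb E[\,|a-a'|\mid\omega,\xi],$$
$$A=\sum_{k\ge0}(c_0B)^kb,\qquad V=\overline{A^2},$$
where $c_0$ is a small constant. By (3), $w=\exp(\overline{\log f'(Ba)})$, so $r,w\in[c,\theta]$. Also $|a-a'|\le b+b'$, $|a-\bar a|\le b$, $\bar b\le2\,\overline{|a-\bar a|}$ and $\langle b^2\rangle\le2\eta$.

The secant slope of $f$ between $Ba$ and $Ba'$ is at most $\theta$. It differs from $w$ by $O(Bb+Bb')$. Hence
$$b\le\theta Bb,\qquad b\le wBb+C((Bb)^2+V),\qquad c_0BA\le A\le\theta BA. \tag{5}$$
Put $x_e=s_v(a_e-\bar a_e)$ and $\delta=x-x'$. The same slope estimate gives
$$|x-rBx|\lesssim A^2+V,\qquad|\delta|\le(1+C(A+A'))\,rB|\delta|. \tag{6}$$

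### Step 1. Two percolation fields

Let $\zeta=cV\in[0,1]$. For $0\le z\le1$ put
$$Y(z)_e=1-(1-\zeta_e)\prod_{i\text{ input of }e}(1-z_i).$$
With $\Sigma=Bz+\zeta$, we have $\max(\Sigma/d,\,\Sigma-\Sigma^2)\le Y(z)\le\Sigma$. Set $\theta_1=(1+\theta)/2$ and
$$\hat r=\min\big(\theta_1,\ re^{C_1(A+A^*)}\big),$$
with $C_1$ large. Let $g$ and $y$ be the largest solutions of
$$g=rY(g),\qquad y=\hat rY(y).$$
Then $g$ is $\mathcal F$-measurable, $g\le y$, $Bg+\zeta\lesssim g$, $By\lesssim y$, and
$$r(Bg+\zeta)\le g+Cg^2. \tag{7}$$
We claim that
$$A\lesssim y,\qquad\bar y\lesssim g. \tag{8}$$

We use the following comparison. Suppose $0\le z\le C$ and
$$z\le\lambda Bz-c(Bz)^2+CV, \tag{9}$$
where $\lambda$ is $r$ or $\hat r$. For a small constant $\varepsilon$, we have $Y(\varepsilon z)\ge\varepsilon Bz-\varepsilon^2(Bz)^2+\zeta/2$. So $\varepsilon z\le\lambda Y(\varepsilon z)$, and $\varepsilon z$ lies below the largest solution.

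*Proof that $A\lesssim y$.* Let $A_v$ be the sum of $A$ over the edges into $v$. By (5), the quantities $A_u$, $A_v$ and $A_e+A_e^*$ are comparable. For small $\kappa$, put
$$\vartheta_v=\min\big(1,(\kappa\log(\kappa/A_v))_+\big),\qquad z_e=s_v^{\vartheta_v}b_e.$$
Then $|\vartheta_u-\vartheta_v|\lesssim\kappa$. We check (9) with $\lambda=\hat r$, choosing $\kappa$ first and then $C_1$. Outside the first case below, $A_e+A_e^*$ is bounded below, so $\hat r=\theta_1$.

- If $\vartheta_u=\vartheta_v=1$, then (5) gives $z\le rBz+C((Bz)^2+V)$, where $Bz\lesssim A\lesssim\kappa$.
- If $\vartheta_u=\vartheta_v=0$, then $z\le\theta Bz$.
- Otherwise $A_e\lesssim\kappa$ and $ws_v^{\vartheta_v}/s_u^{\vartheta_u}=w^{1-\vartheta_v}r^{\vartheta_v}(1+O(\kappa))$. Hence $z\le(\theta+C\kappa)Bz+CV$.

Each case implies (9), so $b\lesssim y$. Since $By\lesssim y$ with a constant independent of $c_0$, we get $A\lesssim y$ for small $c_0$.

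*Proof that $\bar y\lesssim g$.* Here $i,j$ run over the inputs of $e$. Put $Y_0=1-\prod(1-y_i)$, so that $Y_0\le By-c\sum_{i<j}y_iy_j$. Let $z^0=y+c_1y^2$ with $c_1$ small. Since $\theta_1<1$,
$$z^0\le\hat r(Y_0+c_1\theta_1Y_0^2)+C\zeta\le\hat r\big(Bz^0-c(By)^2\big)+C\zeta.$$
By (5), $A_i^*\le\theta A_e^*+CA_e$. With $C_2=C_1/(1-\theta)$, this gives
$$\hat r_ee^{-C_2A_e^*}\le r_ee^{CA_e}e^{-C_2A_i^*}.$$
So $z=z^0e^{-C_2A^*}$ satisfies $z\le rBz-c(Bz)^2+C(A^2+V)$. By Jensen's inequality, $\bar z$ satisfies (9) with $\lambda=r$. This proves (8).

### Step 2. The cubic mass

Put
$$M=\langle y^2y^*\rangle,\qquad M_0=\langle g^2g^*\rangle\le M.$$
Suppose $A_e>\tau$, and follow the largest input upstream. By (5), $A$ grows by a factor at least $1/\theta_1$ at each step, until a second input is comparable to the largest. Since $A$ is bounded, some vertex within distance $C_\tau$ has two incoming values at least $c\tau$. By (8), $y^2y^*\gtrsim\tau^3$ on those edges. Therefore
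$$\langle1;A>\tau\rangle\le C_\tau M. \tag{10}$$
In particular $M>0$.

Let $(z,\lambda)$ be $(y,\hat r)$ or $(g,r)$. Let $z_{(1)}\ge z_{(2)}\ge z_{(3)}$ be the three largest values of $z$ into $o$. We claim that, for some fixed $\gamma\in(0,1/2]$,
$$\langle z^2z^*\rangle\lesssim\mathbb E[z_{(1)}z_{(2)}z_{(3)}]+\langle\zeta^2g^*\rangle,\qquad\langle y^{2+\gamma}(y^*)^{1-\gamma}\rangle\lesssim M. \tag{11}$$

For $\gamma\ge0$, let $N_\gamma=\langle z^{2+\gamma}(z^*)^{1-\gamma}/\lambda\rangle$. Let $n_j$ be the second largest $z_i$ with $i\neq j$. Let $\Pi_i$ be the sum of $z_jz_l$ over pairs $j<l$ avoiding $i$. For any $\kappa>0$,
$$(z_j^*)^{2+\gamma}/\lambda_j\le(1+\kappa)\theta_1\sum_{i\ne j}z_i^{2+\gamma}+C_\kappa\big(n_j^{2+\gamma}+(\zeta_j^*)^{2+\gamma}\big),$$
$$\sum_{j\ne i}z_j^{1-\gamma}\le d^\gamma\big((z_i^*)^{1-\gamma}/\lambda_i+\Pi_i^{1-\gamma}\big).$$
Multiply the first inequality by $z_j^{1-\gamma}$, sum over $j$, and use the second. Choosing $(1+\kappa)\theta_1d^\gamma<1$, we get
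$$N_\gamma\lesssim\mathbb E\sum_i\big(n_i^{2+\gamma}z_i^{1-\gamma}+z_i^{2+\gamma}\Pi_i^{1-\gamma}\big)+\langle\zeta^{2+\gamma}(g^*)^{1-\gamma}\rangle.$$
The last term uses (8) and Jensen's inequality.

For $\gamma=0$ the sum is $O(z_{(1)}z_{(2)}z_{(3)})$, which proves the first claim. For $\gamma>0$ and $z=y$, the sum is $O(y_{(1)}^2y_{(2)})$, whose mean is $O(M)$. On $\{\zeta\le\tau\}$ we have $\zeta^{2+\gamma}\lesssim\tau\,\overline{y^{2+\gamma}}$, so for small $\tau$ this part of the last term is absorbed into $N_\gamma$. The part on $\{\zeta>\tau\}$ is $O(M)$ by (10) and Markov's inequality. This proves (11).

### Step 3. Finite clusters bound $M_0$

Perform $r$-percolation, and independently mark each directed edge with probability $\zeta_e$. Call $e$ *alive* if it is open and is either marked or has an alive input. Since clusters are finite, $g_e$ is the conditional probability that $e$ is alive.

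The edges alive in both directions form a forest with finite components. A vertex with three alive incoming edges has degree at least three in this forest. A leaf requires an alive incoming edge whose reverse is marked. A finite tree has at least as many leaves as vertices of degree at least three. So mass transport gives $\mathbb E[g_{(1)}g_{(2)}g_{(3)}]\le\langle\zeta g^*\rangle$.

By Cauchy–Schwarz, $A^2\lesssim\sum_k(2dc_0^2B)^k(b^2)$. Using (11), (1) and $Bg\lesssim g$, we obtain
$$M_0\lesssim\langle A^2g^*\rangle\lesssim\langle b^2g^*\rangle\lesssim\eta. \tag{12}$$

### Step 4. Entropy gives $M\lesssim M_0$

At each vertex, select each incoming edge $i$ independently with probability $y_i$. If exactly one edge $i$ is selected, keep it only with probability $\zeta_i^*$. Let $q$ be the law of the resulting set $S$. Its edge marginals are $\pi=yy^*/\hat r$, which is symmetric.

Put $\varphi(s,t)=s\log(s/t)-s+t$. Lemma 5(c) implies
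$$\tfrac12\langle\pi\log(\pi/\bar\pi)\rangle\le\mathbb E\sum_S\varphi(q(S),\bar q(S)). \tag{13}$$
Each term on the right can only increase if $\bar q(S)$ is replaced by another $\mathcal F$-measurable variable.

Put $\alpha=(r\bar\pi/(gg^*))^{1/2}$, with $\alpha=0$ where $\bar\pi=0$. Let $t=\alpha g$ and $t^S=\prod_{i\in S}t_i$. Replace $\bar q(S)$ by $1$, $t_i\zeta_i^*$ and $t_it_j$ for $S=\emptyset$, $\{i\}$ and $\{i,j\}$ respectively. We have $q(\{i\})\le y_i\zeta_i^*$, $q(S)\le y^S$ and $\varphi(q(\emptyset),1)\le(\sum_i\pi_i)^2$. So the right side of (13) is at most
$$\Big\langle\pi\log\frac yt\Big\rangle-\mathbb E\sum_{|S|\ge3}\bar q(S)\log\frac{\bar q(S)}{t^S}+\mathbb E\Big[\sum_it_i\zeta_i^*+\sum_{i<j}t_it_j-\sum_{|S|=1,2}q(S)\Big]+CM.$$
The logarithmic terms are integrable because $\bar\pi\lesssim\min(g,g^*)$.

By (1), the first term equals
$$\tfrac12\langle\pi\log(\pi/\bar\pi)\rangle+\tfrac12\langle\pi\log(\hat r/r)\rangle.$$
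Here $\langle\pi\log(\hat r/r)\rangle\lesssim M$ by (8). Next, $\alpha_i\alpha_j\le(\alpha_i^2+\alpha_j^2)/2$ and $\alpha_i\le(\alpha_i^2+1)/2$. With (7), these give
$$\sum_it_i\zeta_i^*+\sum_{i<j}t_it_j\le\tfrac12\sum_i\big(\bar\pi_i(1+Cg_i^*)+g_i\zeta_i^*\big).$$
Its mean is at most $\frac12\langle\pi\rangle+CM$.

Let $Q=\mathbb E\sum_{|S|\ge3}q(S)$, so that $\mathbb E[y_{(1)}y_{(2)}y_{(3)}]\le Q\lesssim M$. Then $\mathbb E\sum_{|S|=1,2}q(S)\ge\frac12\langle\pi\rangle-CQ$. Thus (13) yields
$$\mathbb E\sum_{|S|\ge3}\bar q(S)\log\frac{\bar q(S)}{t^S}\le CM. \tag{14}$$

Since $g_j\lesssim g_i^*$ for $j\ne i$, we have $\prod_{i\in S}g_i/g_i^*\lesssim1$. So $t^S\lesssim\sum_i\bar\pi_i^{3/2}$ when $|S|\ge3$. Cauchy–Schwarz and (8) give $\bar\pi^2\lesssim g^*\,\overline{y^2y^*}$. Multiplying this by its reverse and applying Hölder's inequality gives
$$\langle\bar\pi^{3/2}\rangle\lesssim M^{3/4}M_0^{1/4}.$$
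By the log-sum inequality, (14) now implies
$$Q\log\frac{Q}{CM^{3/4}M_0^{1/4}}\le CM.$$
By (11) and $\zeta\lesssim g$, we also have $M\lesssim Q+M_0$. These two bounds are incompatible if $M_0/M$ is small. Hence
$$M\lesssim M_0\lesssim\langle b^2g^*\rangle,\qquad M\to0. \tag{15}$$

### Step 5. Distant fluctuations cancel

Let $\tilde r=re^{-C_3(g+g^*)}$ with $C_3$ large, and let $\mathcal T=\tilde rB$. By (7), $g-\mathcal Tg\gtrsim gg^*$. Hence $\mathcal T^kg\le g$ and $\sum_k\mathcal T^k(gg^*)\lesssim g$. By (1), every field $F\ge0$ satisfies
$$\sum_{k\ge0}\langle gg^*\,\mathcal T^kF\rangle\lesssim\langle Fg^*\rangle. \tag{16}$$

Put $U=x-\mathcal Tx$. Then $\bar U=0$, and (6) and (8) give
$$|U|\lesssim Z:=y^2+\overline{y^2}+yg^*.$$
For $N\ge1$, let $G_N=\{Z\le N(g^*)^2,\ g^*\le Ng\}$. We claim that
$$\langle Zg^*;G_N^c\rangle\le\varepsilon_NM, \tag{17}$$
where $\varepsilon_N$ denotes a sequence tending to zero that does not depend on $\eta$.

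By (11), $\langle Z^{1+\gamma/2}(g^*)^{1-\gamma}\rangle\lesssim M$. So $\langle Zg^*;Z>N(g^*)^2\rangle\lesssim N^{-\gamma/2}M$. On the $\mathcal F$-measurable set $\{g^*>Ng\}$, use
$$\bar Z\lesssim\overline{y^2}+gg^*,\qquad y^2\le N^{\gamma/2}yg^*+Z1_{\{Z>N^\gamma(g^*)^2\}}.$$
Since (11) also gives $\langle g(g^*)^2;g^*>Ng\rangle\lesssim N^{-\gamma}M$, the claim follows.

Let $U^\sharp=U1_{G_N}-\overline{U1_{G_N}}$. Then $|U^\sharp|\lesssim N^3g^2$, and $U^\sharp$ vanishes unless $g\le\sqrt Ng^*$. So $\|U^\sharp/\sqrt g\|^2\le C_NM$.

Apply Lemma 5(a) to $K=\sqrt{g^*}\,\mathcal T^k\sqrt g$. The block with $e_j=e$ has rank one, and its squared norm is at most
$$C\,\theta^j(\mathcal T^jg)_e\;\theta^{k-j}(\mathcal T^{k-j}g)^*_e\le C\theta^k.$$
By Cauchy–Schwarz, $\langle gg^*|\mathcal T^kU^\sharp|\rangle\le C_N(k+2)\theta^{k/2}M$. By (16) and (17), the corresponding terms for $U-U^\sharp$ sum to $O(\varepsilon_NM)$.

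Also, (16) shows that $\mathcal T^\ell x=\sum_{k\ge\ell}\mathcal T^kU$ in the seminorm $\langle gg^*|\cdot|\rangle$. Therefore
$$\langle gg^*|\mathcal T^\ell x|\rangle\le\varepsilon_\ell M. \tag{18}$$

On $\{g\le\tau\}$, the values of $g$ that are $k$ steps upstream are at most $C^k\tau$. So $|\mathcal T^kU^\sharp|\lesssim N^3C^k\tau g$ there. Writing $x=\sum_{k<\ell}\mathcal T^kU+\mathcal T^\ell x$, we obtain
$$\langle gg^*|x|;g\le\tau\rangle\lesssim(\varepsilon_N+\varepsilon_\ell+N^3C^\ell\tau)M.$$
Moreover $\overline{|x|}\lesssim g$, so (11) gives $\langle gg^*|x|;g>Ng^*\rangle\lesssim N^{-\gamma}M$. Together, these show that
$$\lim_{\tau\to0}\ \sup_\eta\ M^{-1}\langle gg^*|x|;\min(g,g^*)\le\tau\rangle=0. \tag{19}$$

### Step 6. Nearby fluctuations cannot sustain themselves

Fix $\tau>0$. Let $D\in\mathcal F$ be the event that $\min(g_i,g_i^*)>\tau$ for some $i$. Then $\mathbb P(D)\le\tau^{-3}M\to0$. We claim that
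$$\mathbb E\Big[\sum_i|\delta_i|;D\Big]=o(M). \tag{20}$$

Suppose not. Along a subsequence, $\mathbb P(D)\ge cM$ and $\mathbb E[\sum_i|\delta_i|\mid D]\ge c$. Choose $\tau_0>0$ with $(1+2C\tau_0)\theta^{\gamma/4}<1$, where $C$ is the constant in (6). Define
$$m=\overline{y^{2+\gamma}(y^*)^{1-\gamma}}+g(g^*)^2+\mathbb P(A>\tau_0\mid\mathcal F).$$
By (10) and (11), $\langle m\rangle\lesssim M$. Note also that $g^2g^*\le m$.

Take a joint subsequential weak limit of our fields, including $\overline{|U|}$, conditioned on $D$. Lemma 6 applies to $m$. The local inequalities persist in the limit. So do the conditional expectation bounds, now conditioned on the limits of the $\mathcal F$-measurable fields.

On $D$, an edge $e$ at distance $n$ pointing toward $o$ has $g_e^*\ge c^{n+1}\tau$. Split according to whether $g_e\le\kappa$, and use $\overline{|\mathcal T^\ell x|}\lesssim g$ and (18). This gives
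$$\mathbb E[\,|\mathcal T^\ell x|_e\mid D]\le C\kappa+C_n\varepsilon_\ell/\kappa.$$
Let $\ell\to\infty$ and then $\kappa\to0$. In the limit, every edge pointing toward $o$ satisfies
$$|\delta|\le\sum_{k\ge0}(rB)^k(|U|+|U'|). \tag{21}$$

Let $e_0$ be such an edge with finite upstream $m$-mass. Write
$$S_n(z)=((rB)^nz)_{e_0}=\sum_eW_ez_e,$$
where $e$ runs over the edges $n$ steps upstream of $e_0$. Then $W_e\le\theta^n$. Also $W_e=O(g_e^*)$, since $g$ is at least $r$ times each of its inputs.

By (7), $S_{n+1}(g)\le S_n(g)+CS_n(g^2)$. The last terms are summable because $g^2g^*\le m$. So $S_n(g)$ is bounded. For every $h>0$,
$$\overline{|U|}\lesssim\overline{y^2}+gg^*\lesssim hg+h^{-\gamma}m/(g^*)^{1-\gamma}+m/h.$$
Take $h=\theta^{n/2}$ and use $W_e=O(\theta^{\gamma n}(g_e^*)^{1-\gamma})$. We get $S_n(\overline{|U|})=O(\theta^{\gamma n/2})$.

Conditional Markov and Borel–Cantelli now give two facts for all large $n$. First, $S_n(|U|+|U'|)\le\theta^{\gamma n/4}$. Second, $A,A'\le\tau_0$ on all edges $n$ steps upstream. By (21) and (6), for large $n$,
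$$S_n(|\delta|)=O(\theta^{\gamma n/4}),\qquad S_n(|\delta|)\le(1+2C\tau_0)S_{n+1}(|\delta|).$$
By the choice of $\tau_0$, this forces $S_n(|\delta|)=0$ for large $n$. Then (6) gives $\delta_{e_0}=0$.

By Lemma 6, at each distance at most two edges pointing toward $o$ have $\delta\ne0$. Iterating $|a-a'|\le\theta B|a-a'|$ gives $\delta_i=0$ for all $i$. This contradiction proves (20).

### End of the proof

Since $x=\mathbb E[\delta\mid\omega,\xi]$, (19) and (20) give $\langle gg^*|x|\rangle=o(M)$. Hence $\langle gg^*b\rangle=o(M)$. We have $b^2\lesssim Z$ everywhere, and $b\lesssim N^{3/2}g$ on $G_N$. By (15) and (17),
$$M\lesssim\langle b^2g^*\rangle\lesssim\varepsilon_NM+N^{3/2}o(M).$$
For large $N$ this contradicts $M>0$. Theorem 8 is proved. ∎

## 4. Linear instability

Let $\nabla_uF=F(\sigma^{u,+})-F(\sigma^{u,-})$. Let $h_u$ be the variance of $1_{\{\sigma_u=+\}}$ under $E_u$. For a Gibbs measure $\mu$,
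$$\mu(F(1-E_u)G)=\mu(h_u\nabla_uF\,\nabla_uG).$$
The total influence of the root spin is
$$\psi_s=\sum_v\nabla_oP_s\sigma_v.$$
The monotone coupling gives $2e^{-s}\le\psi_s\le2e^{ds}$. By finite speed of propagation, $\sum_u\|\nabla_u\psi_s\|_\infty$ is bounded on bounded time intervals.

### The linearized generator

A *form* is a function $\psi$ not depending on $\sigma_o$. We extend it equivariantly to all edges of the cube $\{\pm1\}^{\mathbb T}$.

Fix $u\sim o$ and the spins off $\{o,u\}$. The four remaining configurations are the corners of a square, with conditional Gibbs weights $\nu_z$. Give the side $zz'$ conductance $(1/\nu_z+1/\nu_{z'})^{-1}$. Let $J_z$ be the product of the two conductances at $z$, divided by $\nu_z$.

On a side in direction $o$, the conductance times $\nabla_o(E_u-1)F$ is a combination of the gradients of $F$ along the two adjacent sides. The coefficient is $J_z$ at a mixed corner $z$, and $-J_z$ at $++$ or $--$. Since $\nu_{++}\nu_{--}>\nu_{+-}\nu_{-+}$,
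$$\max(J_{++},J_{--})<\min(J_{+-},J_{-+}).$$
Let $J$ be the midpoint of this gap.

Give sign $+1$ to the two sides through $+-$, and $-1$ to the other two. The signed sum of a gradient around the square is zero. So we may subtract $J$ times the product of the signs from the coefficient of every pair of sides. The resulting $4\times4$ matrix is symmetric and has strictly positive off-diagonal entries.

It follows that $\partial_s\psi_s=\mathcal L\psi_s$, where
$$\mathcal L\psi(\sigma)=k_0(\sigma)\psi(\sigma)+\sum_\iota k_\iota(\sigma)\psi(\iota\sigma)+\sum_{|u|\ge2}(E_u-1)\psi(\sigma).$$
Here $\iota$ ranges over the moves to the three other sides of each of the $d$ squares, re-rooted when necessary. The coefficients are local, and $k_\iota\ge c$.

For any invariant law $\nu$, the moves in the square of $u$ are reversible for $h_o\cdot(\nu E_{\{o,u\}})$. The flip at a vertex $u$ with $|u|\ge2$ is reversible for $h_o\cdot(\nu E_u)$. Put $\mathcal Q_\nu(\phi)=\nu(h_o\phi\,\mathcal L\phi)$.

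**Proposition 9.** For every $\mu\in\mathcal G\setminus\{\mu^\pm\}$ there is a local form $\phi>0$ with $\mathcal Q_\mu(\phi)>0$.

*Proof.* The messages of $\mu$ have a copy for which $r$-percolation has infinite clusters. This follows from Theorem 8 if $\mu\ne\mu^0$. For $\mu^0$ it follows from $r=\theta>1/(d-1)$.

*A stationary walk.* Let $z_e$ be the conditional probability that $e$ is open and has an infinite open path upstream. Put $\pi=zz^*/r$ and
$$F_{ij}=z_iz_j\,\mathbf E\frac1{1+N_{ij}},$$
where $\mathbf E$ averages over $N_{ij}$, a sum of independent Bernoulli($z_l$) variables over $l\ne i,j$. Then $\sum_{j\neq i}F_{ij}=\pi_i$. So the nonbacktracking walk that enters along $i$ and leaves against $j$ with probability $F_{ij}/\pi_i$ is stationary under the $\pi$-biased law.

By (1), the stationary mean of $\log(r_i\pi_i/F_{ij})$ is
$$\kappa_0=\langle\pi\rangle^{-1}\,\mathbb E\sum_{i\ne j}F_{ij}\log\frac{z_iz_j}{F_{ij}}.$$
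This is positive provided some vertex has three positive incoming values with positive probability. Since $z\le\theta Bz$, every edge with $z>0$ has a vertex with two positive inputs upstream. Apply this twice. Positivity propagates downstream, so the second vertex has three positive incoming values.

*Large covariances in tubes.* For $|v|=k$, let $\Lambda$ be the $R$-neighborhood of the geodesic from $o$ to $v$. Sample $\sigma\sim\mu_a$, independently of everything else given $a$. Let $\rho_e^\Lambda$ be the edge correlations under $E_\Lambda$. The Markov property gives $\operatorname{Cov}_\Lambda(\sigma_o,\sigma_v)\gtrsim\prod\rho_e^\Lambda$, with the product over the geodesic.

By Jensen's inequality, $\mathbb E[\,|\rho_e^\Lambda-\rho_e|\mid a]$ is at most a constant times the corresponding error for the edge marginal given the spins outside the $R$-neighborhood of $e$. This bound does not depend on the geodesic, and tends to zero as $R\to\infty$.

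Fix $R$ large. Jensen's inequality for $k$ steps of the stationary walk gives
$$\sum_{|v|=k}\mu(\operatorname{Cov}_\Lambda(\sigma_o,\sigma_v))\ge c\,e^{\kappa_0k/2}. \tag{22}$$

*Comparison with the dynamics.* Let $P_t^\Lambda$ update only the spins in $\Lambda$. Duhamel's formula and monotonicity give
$$\mu(\sigma_o(P_t^\Lambda-P_t)\sigma_v)=\int_0^t\sum_{u\notin\Lambda}\mu(h_u\,\nabla_uP_s^\Lambda\sigma_o\,\nabla_uP_{t-s}\sigma_v)\,ds\ge0.$$
The set $\Lambda$ has size $O_R(k)$ and cutwidth $O_R(1)$. The canonical-path bound [BKMP] says that the relaxation time is at most $C|\Lambda|e^{C\cdot\text{cutwidth}}$, and its proof is unaffected by bounded boundary fields. So at $t=k^3$, the operators $P_t^\Lambda$ and $E_\Lambda$ differ by at most $e^{-ck^2}$ in $L^2(\mu)$.

All terms in the following sum are nonnegative, so (22) gives
$$2\int_0^{k^3}\mu(h_o\psi_s)\,ds=\sum_v\mu(\sigma_o(1-P_{k^3})\sigma_v)\ge c\,e^{\kappa_0k/2}-o(1).$$
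Thus $\mu(h_o\psi_s^2)$ is unbounded. Its derivative $2\mathcal Q_\mu(\psi_s)$ is therefore positive for some $s$.

Freezing distant spins in $\psi_s$ gives a local form with $\mathcal Q_\mu>0$. Taking its absolute value cannot decrease $\mathcal Q_\mu$. Adding a small constant then gives $\phi$. ∎

## 5. Instability amplifies the initial bias

**Proposition 10.** Let $0<p<1$. If neither $\mu^+$ nor $\mu^-$ is a limit point of $\mu_t^p$, then $\partial_p\mu_T^p(\sigma_o)\to\infty$ as $T\to\infty$.

*Proof.* Russo's formula and mass transport give $\partial_p\mu_T^p(\sigma_o)=\mu_0(\psi_T)$.

The set of limit points is compact. By Lemma 4 and Proposition 9, there are $\kappa>0$ and finitely many positive local forms with the following property. For every $S$ and all large $t_0$, one of these forms satisfies
$$\mathcal Q_{\mu_t}(\phi)\ge\kappa\,\mu_t(h_o\phi^2)\qquad\text{for all }t\in[t_0,t_0+2S]. \tag{23}$$
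Choose $R\ge2$ so that these forms depend only on the $R$-ball. Let $L_R$ and $\mathcal L_R$ omit the flips outside that ball.

Fix $T$, and put $\psi=\psi_{T-t}$ and $\ell=\log\psi$. Let $\mathcal R(t)$ be the $\mu_t$-mean of the sum, over all moves of $\mathcal L_R$, of the ratio of $\psi$ after the move to $\psi$ before it.

*An a priori bound.* We use $\varrho-1-\log\varrho\ge0$ for distant flips, and the fact that $\log\varrho$ is sublinear for the other moves. This gives
$$-\tfrac d{dt}\mu_t(\ell)=\mu_t(\mathcal L\psi/\psi-L\ell)\ge c\,\mathcal R(t)-C. \tag{24}$$
Since $\psi_T\le2e^{dT}$, we get $\int_0^T\mathcal R\le CT$.

By invariance, the change of $\ell$ under re-rooting at a neighbor has a symmetric law. Its second moment is therefore $O(\mathcal R)$. Lemma 5(b) gives
$$\operatorname{Var}_{\mu_t}\ell\lesssim\mathcal R(t). \tag{25}$$

*The Lyapunov function.* For one of our forms $\phi$, put
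$$W=h_o\phi^2,\qquad G(t)=\frac{\mu_t(W\ell)}{\mu_t(W)},\qquad F=W(\ell-G).$$
By (25), $|G-\mu_t(\ell)|^2+\mu_t(F^2)\lesssim\mathcal R$. Flips outside the $R$-ball do not change $W$, so concavity of the logarithm gives
$$-\mu_t(W)\,G'(t)\ge\mu_t(W\mathcal L_R\psi/\psi)-\mu_t(L_RF).$$

For the first term, let $\varrho_\iota$ be the ratio of $\psi/\phi$ after and before a move $\iota$ of $\mathcal L_R$, with rate $k_\iota$. Then
$$W\mathcal L_R\psi/\psi-h_o\phi\,\mathcal L\phi\ge\sum_\iota h_ok_\iota\,\phi(\sigma)\phi(\iota\sigma)\big(\min(\varrho_\iota,2)-1\big).$$
Under the reversible measures of Section 4, the corresponding terms on the right have nonnegative mean, because $\min(\varrho,2)+\min(1/\varrho,2)\ge2$. These terms are bounded. By Lemma 4, their $\mu_t$-mean is at least $-C\varepsilon(t)$.

For the second term, clip $F$ to $[-K,K]$, where $K\ge1$. The clipped part contributes at most $CK\varepsilon(t)$. With $\sigma^u$ denoting the flip at $u$, the remainder contributes at most
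$$\frac CK\sum_{|u|\le R}\mu_t\big(F(\sigma^u)_+^2+F(\sigma)^2\big).$$
This is $O(\mathcal R/K)$, since $F(\sigma^u)_+\lesssim|\ell-G|+\log_+(\psi(\sigma^u)/\psi(\sigma))$. So whenever (23) holds,
$$-G'(t)\ge\kappa-CK\varepsilon(t)-C\mathcal R(t)/K. \tag{26}$$

*Summing over time.* In each interval $[jS,(j+1)S]\subset[0,T]$, choose $t_j$ at which $\mathcal R$ is at most its average over the interval. For large $j$, apply (26) on $[t_j,t_{j+1}]$ with a single form.

Replacing $G(t_j)$ by $\mu_{t_j}(\ell)$ costs $C(1+\mathcal R(t_j))$. These costs sum to at most $CT/S$. On the initial and final intervals, which have bounded length, use (24). Since $\int_0^T\varepsilon=O(\sqrt T)$, we obtain
$$\mu_0(\log\psi_T)\ge(\kappa-C/K-C/S)\,T-o(T).$$
Take $K$ and $S$ large and apply Jensen's inequality. ∎

**Proof of Theorem 1.** The function $p\mapsto\mu_T^p(\sigma_o)$ is increasing and takes values in $[-1,1]$. By Fatou's lemma, its derivative tends to infinity only on a null set. Proposition 10 shows that, for almost every $p$, one of $\mu^\pm$ is a limit point.

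For $p>1/2$, monotonicity and symmetry give $\mu_t^p(\sigma_o)\ge0$, so that limit point is $\mu^+$. The set of limit points is connected and contained in $\mathcal G$. By Lemma 7, it equals $\{\mu^+\}$.

For arbitrary $p>1/2$, choose $p'\in(1/2,p)$ for which convergence holds. Then $\mu_t^p$ is stochastically between $\mu_t^{p'}$ and $\mu_t^1$, both of which converge to $\mu^+$.

Finally, $|P_tF(\sigma)-P_tF(+)|$ is at most a constant times $\sum_v(P_t\sigma_v(+)-P_t\sigma_v(\sigma))$, summed over the support of $F$. Its mean tends to zero. ∎

**Proof of Corollary 3.** At a fixed time, finite speed of propagation shows that the magnetization per vertex converges in probability to $\mu_t^p(\sigma_o)$. This gives part 1.

For part 2 we use [GSS, Theorem 1]. For $d\ge7$ it provides $\varepsilon_0(d)<1$ with the following property at all large $\beta$. For each $\varepsilon>\varepsilon_0(d)$, with high probability over the graph, the chain from any start of magnetization at least $\varepsilon$ is within $n^{-10}$ of the conditioned measure for $C\log n\le t\le e^{n/C}$. Since $\mu^+(\sigma_o)\to1$ as $\beta\to\infty$, part 1 brings the chain into this region in bounded time. ∎

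## 6. The unbiased start

**Proof of Theorem 2.** By Lemma 4, all limit points lie in $\mathcal G$. They are invariant under the global spin flip, so they are not $\mu^\pm$.

Suppose $(d-1)\theta^2<1$. It suffices to show that every field solving (2) is deterministic. Otherwise, take the copies from Section 3 and put $\Delta=a-a'$, so that $\|\Delta\|^2=2\eta$. Choose $k$ with
$$\kappa_k:=d(k+2)\big((d-1)\theta^2\big)^{k/2}<1/4.$$
Let $S$ be the set of edges within distance $k$ of an edge where $Bb+Bb'>\tau$. For fixed $\tau$, $\langle1_S\rangle\to0$ as $\eta\to0$. Iterating the secant identity $k$ times gives
$$|\Delta-(wB)^k\Delta|\le(\theta B)^k(|\Delta|1_S)+C_k\tau B^k|\Delta|.$$

Apply Lemma 5(a) to $(wB)^k\Delta$. Apply it also, with the trivial $\sigma$-field, to the centered part of $|\Delta|1_S$. The mean part of $|\Delta|1_S$ has norm $O(\langle1_S\rangle^{1/2}\|\Delta\|)$. Therefore
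$$\|\Delta\|\le\big(2\kappa_k+C_k\tau+C_k\langle1_S\rangle^{1/2}\big)\|\Delta\|.$$
This is impossible when $\tau$ and then $\eta$ are small. Hence $\mathcal G\subset\{\mu^-,\mu^0,\mu^+\}$, and $\mu_t\to\mu^0$.

Suppose instead that $(d-1)\theta^2>1$. If $\mu^0\in\mathcal G$, apply Lemma 5(a), with trivial $\sigma$-field, to $K=B^k$ and the spin at the head of each edge. Under $\mu^0$, spins at distance $k$ have correlation $\theta^k$. We get $(d-1)^k\theta^k\lesssim(k+2)(d-1)^{k/2}$, which fails for large $k$. So $\mu^0$ is not a limit point. ∎
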